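\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{The Bender--Wu problem for anharmonic oscillators of arbitrary degree via infinite Blaschke products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract:}
In 1969, Bender and Wu predicted that the energy levels of a given parity of the quartic oscillator are branches of a single analytic function of the coupling constant. Eremenko and Gabrielov proved this in 2009. We settle the corresponding problem for all the oscillators $x^2+gx^{2m}$, and for every family $P(x)+\alpha x^j$ on the half-line, where $P$ is a real monic polynomial and $2\le j<\deg P$. A centrifugal term is allowed. We also prove that any $k$ distinct levels can be continued simultaneously to any $k$ distinct levels, so the levels are algebraically independent over the meromorphic functions of $\alpha$. The proof approximates the eigenvalue equation by one involving an infinite Blaschke product, or a quotient of Gamma functions when $j=2$, and follows the merging of the components of its sublevel sets.

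\section{Introduction}

Fix integers $d>j\ge2$, a real monic polynomial $P$ of degree $d$, and a real number $s\ge0$. For $\alpha,\lambda\in\C$, consider
\begin{equation}\label{ode}
-y''+\Big(\frac{s(s-1)}{x^2}+P(x)+\alpha x^j\Big)y=\lambda y,\qquad x>0.
\end{equation}
Exactly one solution $\psi$ has the form $x^s(1+O(x^2))$ as $x\to0$. We call $\lambda$ an \emph{eigenvalue} at $\alpha$ if $\psi(x)\to0$ as $x\to+\infty$. These pairs $(\alpha,\lambda)$ form an analytic curve $\mathcal Z\subseteq\C^2$, the \emph{spectral locus}. For real $\alpha$, the eigenvalues are real-analytic functions
\[
\lambda_0(\alpha)<\lambda_1(\alpha)<\cdots,
\]
called the \emph{levels}.

If $P$ and $x^j$ are even, then $s=0$ and $s=1$ give the even and the odd levels of the oscillator on the whole line. The value $s=\ell+(N-1)/2$ gives the levels of angular momentum $\ell$ for the radial potential $P(|x|)+\alpha|x|^j$ in $\R^N$.

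\subsection{Background}

Bender and Wu \cite{BW} studied the potential $x^2+gx^4$ for complex $g$ by WKB approximation and numerical computation. They found infinitely many branch points at which levels are exchanged, and predicted that all levels of one parity are analytic continuations of each other. Simon \cite{Si} developed the rigorous theory of coupling constant analyticity, including the potentials $x^2+gx^{2m}$. A rescaling turns these into $x^{2m}+\alpha x^2$. Voros \cite{Vo} and Delabaere and Pham \cite{DP} investigated the quartic case by exact WKB methods. The prediction was established forty years after it was made.

\begin{thm}[Eremenko--Gabrielov \cite{EG}]\label{EGthm}
For the potential $x^4+\alpha x^2$ on the line, the even levels are branches of one analytic function of $\alpha$, and so are the odd levels.
\end{thm}

Their proof uses Nevanlinna's description of the equation by asymptotic values, together with an action of a braid group. The method also handles certain cubic and quasi-exactly solvable families \cite{EG,EG2}. Alexandersson and Gabrielov \cite{AG} and Alexandersson \cite{Al} applied it in arbitrary degree, with all the lower coefficients of the potential, or of the even potential, allowed to vary. Their paths move many coefficients at once, so their results do not decide what a single coupling constant can do. This leaves the following question.

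\medskip
\noindent\textbf{Problem.} \emph{Are all levels of one parity of $x^2+gx^{2m}$ analytic continuations of each other in $g$? More generally, is the spectral locus of \eqref{ode} irreducible?}
\medskip

To our knowledge, the first question has remained open for every $m\ge3$.

\subsection{Our main result}

For $k\ge1$, define the Riemann surface
\[
\mathcal S_k=\{(\alpha,\mu_1,\dots,\mu_k):\ \mu_1,\dots,\mu_k\text{ are distinct simple eigenvalues at }\alpha\}.
\]
Here $\alpha$ is a local coordinate. A path in $\mathcal S_k$ is a simultaneous analytic continuation of $k$ eigenvalues.

\begin{thm}\label{main}
The spectral locus of \eqref{ode} is irreducible, and $\mathcal S_k$ is connected for every $k\ge1$. In particular, for any two ordered $k$-tuples of distinct levels, continuation along some closed path in the $\alpha$-plane carries the first to the second.
\end{thm}

\begin{cor}\label{BWcor}
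Let $m\ge2$, and let $E_n(g)$, $g>0$, be the levels of $-y''+(x^2+gx^{2m})y$ on the line. Any two levels of the same parity are analytic continuations of each other along a closed path in $\C\setminus\{0\}$. The same holds for any two ordered $k$-tuples of distinct levels, all of one parity.
\end{cor}

\begin{cor}\label{indep}
The levels $\lambda_0,\lambda_1,\dots$ of \eqref{ode} are algebraically independent over the field of meromorphic functions of $\alpha\in\C$.
\end{cor}

\begin{rem}
\emph{(1)} Theorem \ref{EGthm} is the case $P=x^4$, $j=2$, $s\in\{0,1\}$, $k=1$. We do not use it. We know of no earlier proof of the case $k\ge2$, even for the quartic oscillator.

\emph{(2)} The case $k=2$ shows that the surface of all triples $(\alpha,\mu_1,\mu_2)$, with $\mu_1,\mu_2$ simple eigenvalues at $\alpha$, has exactly two components: the diagonal and its complement.

\emph{(3)} We do not treat non-even potentials on the whole line, and we do not classify the singularities of the levels.
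\end{rem}

\subsection{The strategy for our main theorem}

The case $k=2$ of Theorem \ref{main} is modelled on a result of D.~Guo, H.~Huang, S.~Li and X.~Zhao \cite{GHLZ}. For a thin Blaschke product $B$, they study the surface $B(z)=B(w)$ through the nested components of $\{|B|<t\}$. Sheets are glued when components merge, and only a finite part of the surface is needed at each stage. If the critical values are eventually distinct, the mergers can be separated, and the surface has exactly two components.

We find a similar structure in $\mathcal Z$. Near the negative $\alpha$-axis, and in a rescaled energy $z$, the eigenvalue equation is close to
\[
\Phi(z)=e^{w}.
\]
The function $\Phi$ has one simple zero for each level, and $w$ is a rapidly varying function of $\alpha$. When $\re w$ is very negative, each low level lies in its own component of a sublevel set of $\Phi$. Moving $\alpha$ toward the negative axis raises the threshold, and these components merge.

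For $j\ge3$, the function $\Phi$ is an infinite Blaschke product. Only finitely many of its critical points lie outside any sublevel set, and this property replaces thinness. For $j=2$, a large exponential factor puts the mergers in order: levels $n$ and $n+1$ are joined while all lower levels are still isolated. Each gluing takes place in a compact part of the model, so it survives the approximation.

For the quartic oscillator, the picture of branch points near this axis goes back to \cite{BW}; see also \cite{DP}. The relation among three subdominant solutions that we use is Sibuya's \cite{Sib}.

Section \ref{pre} collects preliminaries. Section \ref{asy} derives the approximate eigenvalue equation. Section \ref{proof} proves Theorem \ref{main}, and Section \ref{cons} proves the corollaries.

\section{Some preliminaries}\label{pre}

\subsection{Solutions and eigenvalues}

Throughout, $W(u,v)=uv'-u'v$ and
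\[
q(x)=P(x)+\alpha x^j-\lambda,\qquad \varphi_0=\frac{2\pi}{d+2},\qquad \vartheta=\frac{2\pi}{j+2}.
\]
The Frobenius series shows that $x^{-s}\psi$ is entire in $(x,\alpha,\lambda)$. We use the Liouville--Green theorem in the following form \cite[Chapter 6, \S11]{Ol}.

\begin{lem}\label{LG}
Let $p$ and $r$ be holomorphic near a ray, with $p\ne0$. Suppose that $\re\int p\,dx$ increases along the ray and that
\[
\mathcal V(x)=\int_x^\infty\big|p^{-1/2}(p^{-1/2})''-r/p\big|\,|dx|<\infty .
\]
Then $y''=(p^2+r)y$ has a solution
\[
y=p^{-1/2}e^{-\int p\,dx}(1+\eta),\qquad |\eta|,\ |\eta'/p|\le e^{\mathcal V}-1 .
\]
It depends holomorphically on parameters if the data do and the hypotheses hold locally uniformly.
\end{lem}

We take $p^2=q$ and $r=s(s-1)/x^2$. On each ray $\arg x\in\{0,\pm\varphi_0\}$, this gives a decaying solution of \eqref{ode}, unique up to a constant. For fixed parameters, its asymptotic form and that of its derivative remain valid at angles less than $3\pi/(d+2)$ from the ray; see \cite{Ol,Sib}.

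Let $u_0$ be the solution decaying on the positive axis, and put $\Delta=W(\psi,u_0)$. Locally in $(\alpha,\lambda)$, this function is holomorphic and is defined up to a nonvanishing factor. We have $\mathcal Z=\{\Delta=0\}$, and an eigenvalue is \emph{simple} if $\partial_\lambda\Delta\ne0$.

At an eigenvalue, integration by parts gives
\begin{equation}\label{form}
\lambda\int_0^\infty|\psi|^2=\int_0^\infty\Big|\psi'-\frac sx\psi\Big|^2+\int_0^\infty(P+\alpha x^j)|\psi|^2 .
\end{equation}
Thus $\re\lambda$ is bounded below, locally uniformly in $\alpha$, and the fibres of $\mathcal Z$ are discrete. For real $\alpha$, the problem is self-adjoint with discrete spectrum. Its eigenvalues are simple, since $\partial_\lambda\Delta$ is a nonzero multiple of $\int\psi^2$. Hence the levels are real-analytic on $\R$.

\subsection{Projections of analytic curves}

The next fact goes back to Julia \cite{Ju} and Tsuji. We include its proof.

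\begin{lem}\label{julia}
Let $X$ be a connected Riemann surface. Let $Z\subseteq X\times\C$ be a nonempty closed analytic curve with discrete fibres over $X$. Then the projection of $Z$ meets every arc in $X$.
\end{lem}

\begin{proof}
Choose $\lambda_*$ so that $F=\{a:(a,\lambda_*)\in Z\}$ is discrete. On $X\setminus F$, put
\[
v(a)=\sup\{-\log|\lambda-\lambda_*|:(a,\lambda)\in Z\},
\]
with $\sup\emptyset=-\infty$. Since $Z$ is closed, $v$ is upper semicontinuous.

If $v(a)$ is finite, the supremum is attained at some $(a,\lambda)\in Z$. Near this point, $Z$ is a finite branched cover of $X$. The average of $-\log|\lambda-\lambda_*|$ over its branches is harmonic, is at most $v$, and equals $v$ at $a$. Therefore $v$ is subharmonic. It is not identically $-\infty$, so $\{v=-\infty\}$ is polar and contains no arc.
\end{proof}

\subsection{The homogeneous oscillator}

Our model equation is
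\begin{equation}\label{model}
-Y''+\Big(\frac{s(s-1)}{\xi^2}+\xi^j\Big)Y=zY .
\end{equation}
Let $\Psi=\xi^s(1+O(\xi^2))$ be its regular solution. Let $Y$ be the decaying solution normalized by
\[
Y\sim\xi^{-j/4}\exp\Big(-\frac{2\xi^{(j+2)/2}}{j+2}\Big)\quad(j\ge3),\qquad
Y\sim\xi^{(z-1)/2}e^{-\xi^2/2}\quad(j=2).
\]
The entire function $G(z)=W(\Psi,Y)$ has simple zeros $0<z_0<z_1<\cdots$, and Weyl's law gives $z_n\sim c\,n^{2j/(j+2)}$.

For $j=2$, the function $G$ is a constant multiple of $1/\Gamma((2s+1-z)/4)$, so $z_n=4n+2s+1$. For $j\ge3$, we have the classical formula
\begin{equation}\label{product}
G(z)=G(0)\prod_{n\ge0}(1-z/z_n);
\end{equation}
see \cite{Sib,DDT}. Indeed, the normalizations of $\Psi$ and $Y$ are then independent of $z$, so Green's identity gives $G'=\int_0^\infty\Psi Y$. Hence $-G'/G$ is the trace $\sum(z_n-z)^{-1}$ of the resolvent.

Define
\[
\Phi(z)=\frac{G(z)}{G(e^{2i\vartheta}z)},\qquad \mathbb H=\{z:\im(e^{i\vartheta}z)>0\}.
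\]
Then $\Phi$ is holomorphic on $\overline{\mathbb H}$, and its zeros are the simple zeros $z_n\in\mathbb H$.

\section{The spectral locus near infinity}\label{asy}

In this section, $R_0>0$ is fixed and $|z|\le R_0$. For large $R$, define a holomorphic function $h(z)$ by
\begin{equation}\label{h}
(\xi^j-z)^{-1/4}\exp\Big(-\int_R^\xi(t^j-z)^{1/2}dt\Big)\sim e^{h(z)}Y(\xi),\qquad \xi\to+\infty .
\end{equation}
For $j\ge3$, this gives
\begin{equation}\label{hprime}
h'(z)=\frac12\int_R^\infty(t^j-z)^{-1/2}dt .
\end{equation}

\subsection{One decaying solution}

\begin{lem}\label{one}
Let $\delta>0$ and $\varphi\in\{0,\pm\varphi_0\}$. Suppose that
\[
\alpha=\sigma^{j+2},\qquad\lambda=\sigma^2z,\qquad|\arg\sigma+\varphi|\le\frac{\pi-\delta}{j+2}.
\]
Fix $R$ sufficiently large. Let $L$ be the path from $b=R/\sigma$ along the circle $|x|=|b|$ to the ray $\arg x=\varphi$, and then along that ray to infinity.

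For large $|\sigma|$, the polynomial $q$ has no zero on $L$. Let $p=\sqrt q$ be the branch close to $\sigma(R^j-z)^{1/2}$ at $b$. There is a decaying solution $y\sim p^{-1/2}\exp(-\int_b^xp)$ on $L$, holomorphic in $(\sigma,z)$, and
\[
\sigma^{s-1/2}W(\psi,y)=e^{h(z)}G(z)+o(1)
\]
uniformly as $\sigma\to\infty$.
\end{lem}

\begin{proof}
Put $\xi=\sigma x$. On the circular part, $q=\sigma^2(\xi^j-z+o(1))\ne0$.

On the ray, write $x=te^{i\varphi}$. Since $e^{i(d+2)\varphi}=1$,
\[
e^{2i\varphi}(x^d+\alpha x^j)=t^d+(\sigma e^{i\varphi})^{j+2}t^j .
\]
This number has argument at most $\pi-\delta$ in absolute value, and modulus at least $\sin(\delta/2)(t^d+|\alpha|t^j)$. For $t\ge|b|$, we also have
\[
|\lambda|\le R_0R^{-j}|\alpha|t^j,\qquad |P(x)-x^d|=o(t^d+|\alpha|t^j),
\]
the latter uniformly as $\sigma\to\infty$. Taking first $R$ and then $|\sigma|$ large, we obtain
\begin{equation}\label{size}
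|\arg(e^{2i\varphi}q)|\le\pi-\delta/2,\qquad |q|\asymp t^d+|\alpha|t^j .
\end{equation}
Thus $q\ne0$ and $\re(e^{i\varphi}p)>0$. Moreover, $|q'|\le C|q|/t$ and $|q''|\le C|q|/t^2$. Lemma \ref{LG} applies, with
\[
\mathcal V(x)\le C\int_{|x|}^\infty\frac{dt}{t^2|q|^{1/2}}\le C'|\xi|^{-1-j/2}.
\]

As functions of $\xi$, both $\sigma^s\psi$ and $\sigma^{1/2}y$ solve \eqref{model} with $\sigma^{-2}P(\xi/\sigma)$ added to the potential. This term tends to zero locally uniformly, so $\sigma^s\psi\to\Psi$.

Take any sequence $\sigma\to\infty$ along which $\arg\sigma$ and $z$ converge. The bounds in Lemma \ref{LG} give a subsequence along which $\sigma^{1/2}y$ converges to a solution of \eqref{model}. On a ray in $|\arg\xi|<\pi/(j+2)$, the limit equals the left side of \eqref{h} times $1+O(|\xi|^{-1-j/2})$. It is therefore $e^{h(z)}Y$. Taking Wronskians proves the assertion.
\end{proof}

From now on, $\sigma=\alpha^{1/(j+2)}$ with $0\le\arg\alpha<2\pi$, and $z=\lambda/\sigma^2$.

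\begin{cor}\label{low}
Let $\delta>0$, and let $D_0,\dots,D_N$ be small discs centred at $z_0,\dots,z_N$. If $0\le\arg\alpha\le\pi-\delta$ and $|\alpha|$ is large, there is exactly one eigenvalue with $z\in D_l$, for each $l\le N$. It is simple and is the continuation of $\lambda_l$ from the positive axis.
\end{cor}

\begin{proof}
Apply Lemma \ref{one} with $\varphi=0$, and use Hurwitz's theorem. For $\alpha>0$, identity \eqref{form} gives $\lambda_0\ge\min_{x\ge0}P(x)$. Hence no level lies below the range $|z|\le R_0$, and the labels are as stated.
\end{proof}

\subsection{The equation near the negative axis}

Put $A=-\alpha$, with $\arg A=\arg\alpha-\pi$, and set
\[
\kappa=\frac{d+2}{2(d-j)},\qquad c_0=2\int_0^1(t^j-t^d)^{1/2}dt,\qquad \Omega=\mathbb H\cap\{|z|<R_0\}.
\]

\begin{prop}\label{two}
There is a sector $\Sigma=\{|A|>r_0,\ |\arg A|<\delta_0\}$, and there are holomorphic functions $B(\alpha,z)$ on $\Sigma\times\Omega$ and $w(\alpha,z)$ on $\Sigma\times\{|z|<R_0\}$, with the following properties. All limits are uniform as $\alpha\to\infty$ in $\Sigma$.
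\begin{itemize}
\item[\emph{(1)}] Locally, $B-e^w$ is a holomorphic multiple of $\Delta(\alpha,\sigma^2z)$.
\item[\emph{(2)}] $B(\alpha,z)\to\Phi(z)$.
\item[\emph{(3)}] $w=-ic_0A^\kappa(1+o(1))$.
\item[\emph{(4)}] If $j\ge3$, then $\partial_zw\to0$. If $j=2$, then $\partial_zw=(\kappa/2+o(1))\log|\alpha|$.
\end{itemize}
\end{prop}

\begin{proof}
\textbf{Step I. An exact equation.}
Let $\gamma=(j+2)\varphi_0\in(0,2\pi)$ and $\delta_0=\frac12\min(\gamma,2\pi-\gamma)$. For $|\arg A|<\delta_0$, Lemma \ref{one} applies with $\delta=\delta_0$ to both of the triples
\[
(\varphi,\sigma_-,z_-)=(-\varphi_0,\sigma,z),\qquad
(\varphi,\sigma_+,z_+)=(\varphi_0,e^{-i\vartheta}\sigma,e^{2i\vartheta}z).
\]
They describe the same $\alpha$ and $\lambda$. Denote the resulting objects by $b_\pm,L_\pm,p_\pm,y_\pm$, and put $G_\pm=\sigma_\pm^{s-1/2}W(\psi,y_\pm)$.

Let $X=4|\alpha|^{1/(d-j)}$. For $|x|\ge X$, we have $|q/x^d-1|\le1/2$. Let $\tilde p$ be the branch of $\sqrt q$ asymptotic to $x^{d/2}$ in $|\arg x|\le\varphi_0$, and put $S(x)=\int_X^x\tilde p$. Continuing inward along $L_\pm$ gives $\tilde p=-p_\pm$ there.

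Normalize the decaying solutions by
\[
u_0\sim\tilde p^{-1/2}e^{-S}\quad(\arg x=0),\qquad
u_\pm\sim\tilde p^{-1/2}e^{S}\quad(\arg x=\pm\varphi_0).
\]
Since $\varphi_0<3\pi/(d+2)$, all three formulas hold on the positive axis. Thus $W(u_0,u_+)=W(u_0,u_-)=2$, and $u_--u_+$ is a multiple of $u_0$. Consequently $W(\psi,u_-)-W(\psi,u_+)$ is a holomorphic multiple of $\Delta$.

We also have $u_\pm=c_\pm e^{S(b_\pm)}y_\pm$, with unimodular constants $c_\pm$. Let $\Gamma$ run from $b_-$ along $L_-$ to $|x|=X$, along that circle through the positive axis, and back along $L_+$ to $b_+$. Put
\[
I=\int_\Gamma\tilde p\,dx=S(b_+)-S(b_-).
\]
By Cauchy's theorem, $I$ is holomorphic in $(\alpha,z)$. We conclude that $G_--c\,e^IG_+$ is a holomorphic multiple of $\Delta$, for a unimodular constant $c$. Define
\[
B=e^{h(z_+)-h(z)}\frac{G_-}{G_+},\qquad w=I+\log c+h(z_+)-h(z).
\]
Since $G(z_+)$ has no zero on $\overline\Omega$, Lemma \ref{one} gives (1) and (2).

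\textbf{Step II. Dependence on $\alpha$.}
Substitute $x=A^{1/(d-j)}t$. The circular arcs at $b_\pm$ contribute $O(1)$ to $I$. By \eqref{size} and dominated convergence,
\[
A^{-\kappa}I\longrightarrow\int(t^d-t^j)^{1/2}dt .
\]
The limiting contour starts at $0$, goes counterclockwise around $1$, and returns to $0$. It encloses no other nonzero root of $t^d-t^j$. This is clear for $\arg A=0$, and \eqref{size} prevents roots from crossing its rays as $\arg A$ varies.

The square root is positive for $t>1$. It therefore equals $\pm i(t^j-t^d)^{1/2}$ on the upper and lower sides of $(0,1)$. The integral is $-ic_0$, which proves (3).

\textbf{Step III. Dependence on $z$.}
We have
\[
\partial_zI=-\frac{\sigma^2}{2}\int_\Gamma\frac{dx}{\tilde p}.
\]
On $L_\pm$, put $\xi=\sigma_\pm x$. The integrand is then $O(|\xi|^{-j/2})|d\xi|$, and $\tilde p/\sigma_\pm\to-(\xi^j-z_\pm)^{1/2}$ for bounded $\xi$. The large circular arc contributes $O((|\sigma|X)^{1-j/2})$.

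If $j\ge3$, dominated convergence and \eqref{hprime} give
\[
\partial_zI\to h'(z)-e^{2i\vartheta}h'(z_+).
\]
Thus $\partial_zw\to0$.

If $j=2$, then $z_+=-z$. On the range $K\le|\xi|\le|\sigma|X/K$, the ratio $-\tilde p/(\sigma_\pm\xi)$ is arbitrarily close to $1$ when $K$ and then $|\alpha|$ are large. The rest of each ray has bounded logarithmic length for fixed $K$. Each of $L_\pm$ therefore contributes $(\frac12+o(1))\log(|\sigma|X)$. Since $|\sigma|X=4|\alpha|^{\kappa/2}$, this proves (4).
\end{proof}

\section{Proof of our main result}\label{proof}

\subsection{The Blaschke product of the model}

Suppose that $j\ge3$, so that $0<\vartheta<\pi/2$. Use the variable $\zeta=e^{i\vartheta}z$, which identifies $\mathbb H$ with the upper half-plane, and put $\zeta_n=e^{i\vartheta}z_n$. By \eqref{product},
\[
\Phi=\prod_{n\ge0}e^{-2i\vartheta}\frac{\zeta-\zeta_n}{\zeta-\overline{\zeta_n}}
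\]
is an infinite Blaschke product. Let $V$ be its set of critical values.

\begin{prop}\label{blaschke}
Let $\re\omega_*<0$ and $e^{\omega_*}\notin V$. Consider two ordered $k$-tuples of distinct roots of $\Phi(z)=e^{\omega_*}$ in $\mathbb H$. Continuation of roots along some closed path in $\{\omega:\re\omega<0,\ e^\omega\notin V\}$ carries the first tuple to the second.
\end{prop}

\begin{proof}
\textbf{Step I. The sublevel sets.}
Write $\zeta=re^{i\theta}$. Then
\[
\zeta\frac{\Phi'}{\Phi}=2i\sin\vartheta\sum_n\frac{z_n}{\zeta+z_n^2/\zeta-2z_n\cos\vartheta},
\]
where the derivative is taken in $\zeta$. The real part of the $n$th denominator is
\[
(r+z_n^2/r)\cos\theta-2z_n\cos\vartheta .
\]
It is positive for all $n$ if $0\le\theta<\vartheta$, and negative for all $n$ if $\pi/2\le\theta\le\pi$. Also $\Phi'(0)\ne0$. Thus all critical points in the closed half-plane lie in $\vartheta\le\theta<\pi/2$.

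In any sector $\delta\le\theta\le\pi-\delta$, the factors with $r\le z_n\le2r$ have modulus at most a constant less than $1$. Their number tends to infinity with $r$, by Weyl's law. Hence $\Phi\to0$ nontangentially at infinity. It follows that, for every $t>0$, only finitely many critical points lie outside $\{|\Phi|<t\}$.

By Lindel\"of's theorem, $\Phi$ has no nonzero limit along a curve tending to infinity in the closed half-plane. Therefore all paths in $\overline\D\setminus(V\cup\{0\})$ can be lifted, and $\Phi$ is a covering over $\D\setminus(V\cup\{0\})$. The monodromy around a point of $V$ has no infinite cycle, since such a cycle would give a nonzero asymptotic value. It therefore moves only finitely many sheets.

\textbf{Step II. Two transitive groups.}
Let $\mathcal G$ be the monodromy group of this covering, acting on the infinite fibre over $e^{\omega_*}$. Let $\mathcal N$ be the normal subgroup given by loops of winding number zero about $0$. This is the group generated by the paths in the statement.

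The group $\mathcal N$ is generated by conjugates of the monodromies around points of $V$. So each of its elements has finite support. It is transitive because the surface
\[
\{(\omega,z)\in\C\times\mathbb H:e^\omega=\Phi(z)\}
\]
is connected. Indeed, this surface covers $\mathbb H\setminus\{z_n\}$, and one circuit around a simple zero changes $\omega$ by $2\pi i$.

Choose $t_0<1$ with $V\subseteq\{|v|<t_0\}$. The preimage of $\{t_0<|v|<1\}$ consists of the lifts of radial segments ending on the real $\zeta$-axis. It is therefore connected. A circle in this annulus gives an element of $\mathcal G$ that acts on the fibre as a single infinite cycle.

\textbf{Step III. Multiple transitivity.}
Label the fibre by $\mathbb Z$ so that this cycle is translation by $1$. A nontrivial $\mathcal G$-invariant partition would consist of the residue classes modulo an integer greater than $1$. A permutation of finite support that preserves this partition fixes each class. This contradicts the transitivity of $\mathcal N$. Thus $\mathcal G$ is primitive.

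The Jordan--Wielandt theorem states that an infinite primitive permutation group containing a nonidentity element of finite support contains the group $\mathrm{Alt}$ of all even permutations of finite support \cite[\S3.3]{DM}. Hence $\mathcal G\supseteq\mathrm{Alt}$. A nonidentity element of $\mathcal N$ fails to commute with some $3$-cycle, so $\mathcal N\cap\mathrm{Alt}$ is nontrivial. Since $\mathrm{Alt}$ is simple, $\mathcal N\supseteq\mathrm{Alt}$. This group is $k$-transitive for every $k$.
\end{proof}

\subsection{Gluing two consecutive levels}

\begin{prop}\label{glue}
Let $0\le k\le n$. There is a path in $\mathcal S_{k+1}$ from a point
\[
(\alpha,\lambda_0(\alpha),\dots,\lambda_{k-1}(\alpha),\lambda_n(\alpha)),\qquad\alpha>0,
\]
to a point of the same form with $\lambda_{n+1}$ in place of $\lambda_n$. Along it, $\alpha\ne0$ and $\arg\alpha$ varies continuously in $[0,2\pi)$.
\end{prop}

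\begin{proof}
Choose discs $D_l=\{|z-z_l|<\rho\}$, $l\le n+1$, with $\rho<1$. We require their closures to be disjoint, to lie in $\mathbb H$, and to contain no other zeros of $\Phi$. Choose $M>0$ so that $2e^{-M}<|\Phi|$ on all their boundaries. We take $R_0$ large enough that $\Omega$ contains these closed discs and the compact paths of the model chosen below. Those paths depend only on $\Phi$.

\textbf{Step I. Isolated levels.}
Let $U_l$ be the set of large $\alpha\in\Sigma$ such that $\re w(\alpha,z)<-M$ on $\overline{D_l}$. For $\alpha\in U_l$, Rouch\'e's theorem shows that
\begin{equation}\label{eig}
B(\alpha,z)=e^{w(\alpha,z)}
\end{equation}
has exactly one root in $D_l$, and that it is simple. If also $\arg\alpha\le\pi-\delta$, this root is the eigenvalue in Corollary \ref{low}, because every eigenvalue satisfies \eqref{eig}.

An analytic continuation of this root remains an eigenvalue, by the identity theorem. Wherever it is a simple root of \eqref{eig}, it is a simple eigenvalue, by Proposition \ref{two}(1).

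\textbf{Step II. The coordinate $w$.}
Put $\tau=-ic_0A^\kappa$. By Proposition \ref{two}(3), $w=\tau+o(|\tau|)$. Fix a small $\theta_0>0$, and apply Rouch\'e's theorem in the disc $|\tau-w|<\theta_0|w|$. For large $w$ with $|\arg w+\pi/2|<\theta_0$, we can solve $w(\alpha,z)=w$ holomorphically for $\alpha=\alpha(w,z)$, with $\tau\sim w$.

For bounded $\omega$ and a large integer $T$, let $\Lambda_T(\omega)$ be the horizontal segment from the line $\re w=-\pi\theta_0T$ to the point $\omega-2\pi iT$. It lies in this sector.

At its left endpoint, $\arg A$ tends to $-\kappa^{-1}\arctan(\theta_0/2)$. Moreover, Proposition \ref{two}(4) shows that $w(\alpha,z)$ varies by only $O(\log T)$ as $z$ varies. For large $T$, the corresponding $\alpha$ therefore lies in every $U_l$, $l\le n+1$, and in a fixed sector covered by Corollary \ref{low}. That corollary joins these endpoints to the positive axis and identifies the levels there. It remains to join two such endpoints.

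\textbf{Case I. $j\ge3$.}
Choose $\omega_*$ with $\re\omega_*<-M-1$ and $e^{\omega_*}\notin V$. Each $D_l$ contains one root of $\Phi(z)=e^{\omega_*}$. Proposition \ref{blaschke} gives a loop based at $\omega_*$ that fixes the roots in $D_0,\dots,D_{k-1}$ and takes the root in $D_n$ to the root in $D_{n+1}$.

Put $\alpha_T(\omega)=\alpha(\omega-2\pi iT,0)$. By Proposition \ref{two}(2) and (4),
\[
B(\alpha_T(\omega),z)-e^{w(\alpha_T(\omega),z)}\longrightarrow\Phi(z)-e^\omega
\]
locally uniformly as $T\to\infty$. The $k+1$ roots that we follow along the loop are simple and distinct, and they stay in a compact subset of $\Omega$. For large $T$, they are approximated by simple, distinct roots of \eqref{eig}, which start and end in the same discs.

Also, $\alpha(w,0)$ lies in every $U_l$ for $w\in\Lambda_T(\omega_*)$. Traverse this segment, then the translated loop, and then the segment backward. By Steps I and II, this gives the required path.

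\textbf{Case II. $j=2$.}
In the coordinates $(w,z)$, equation \eqref{eig} becomes
\begin{equation}\label{chart}
e^w=B(\alpha(w,z),z).
\end{equation}
The right side tends to $\Phi(z)$ uniformly as $w\to\infty$. Thus, for large $w$ in the sector with $\re w<-M$, equation \eqref{chart} has exactly one root in each $D_l$, and that root is simple.

Choose $a\in D_n$ and $a'\in D_{n+1}$ with $0<|\Phi|<e^{-M-1}$ at both points. Join them by a simple arc in $\{\re z>z_n-\rho\}$ avoiding the zeros of $\Phi$, and choose a branch of $\log\Phi$ near the arc. By Rouch\'e's theorem, for large $T$, equation \eqref{chart} has a holomorphic solution near this arc of the form
\[
w=\omega_T(z)-2\pi iT,\qquad\omega_T\to\log\Phi .
\]

Now follow the root in $D_n$ along $\Lambda_T(\omega_T(a))$. It arrives at $z=a$. Next follow the solution just constructed from $a$ to $a'$. Finally, follow the root in $D_{n+1}$ backward along $\Lambda_T(\omega_T(a'))$.

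This path lies in the smooth part of the curve \eqref{chart}. Near its initial point, the curve consists of simple eigenvalues. By the identity theorem, it consists of eigenvalues along the whole path, and the zeros of $\partial_\lambda\Delta$ on it are discrete. A small perturbation of the path avoids them.

It remains to show that the lower levels stay isolated. Along the path, $\re w\le C$, with $C$ independent of $T$, and $\re z>z_n-\rho$. Let $l<n$ and $z'\in\overline{D_l}$. Then $\re(z'-z)\le-4+2\rho<-2$. By Proposition \ref{two}(4),
\[
\re w(\alpha,z')\le C-\kappa\log|\alpha|+o(\log|\alpha|)<-M
\]
for large $T$. So $\alpha$ stays in $U_l$ for every $l<n$. The corresponding eigenvalues remain simple, remain in their discs $D_l$, and never meet the moving eigenvalue. Steps I and II complete the path.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We use induction on $k$, starting from $\mathcal S_0=\C$. Suppose that $\mathcal S_k$ is connected, and let $\mathcal Y$ be a component of $\mathcal S_{k+1}$. Consider the closed analytic curve
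\[
\{(a,\lambda)\in\mathcal S_k\times\C:\ \lambda\text{ is an eigenvalue at }\alpha(a)\},
\]
and let $Z$ be its irreducible component containing $\mathcal Y$. The points of $Z$ where $\lambda$ is multiple, or equals one of the first $k$ eigenvalues, form a discrete set. Removing them leaves a connected set, which is therefore $\mathcal Y$.

By Lemma \ref{julia}, the projection of $Z$ meets the arc
\[
\{(\alpha,\lambda_0(\alpha),\dots,\lambda_{k-1}(\alpha)):1\le\alpha\le2\}.
\]
At a point of $Z$ above this arc, the last coordinate is a level $\lambda_n(\alpha)$, and it is simple. If $n<k$, then the last coordinate agrees locally with one of the first $k$. It then does so on all of $Z$, which is impossible. Hence $n\ge k$, and
\[
(\alpha,\lambda_0(\alpha),\dots,\lambda_{k-1}(\alpha),\lambda_n(\alpha))\in\mathcal Y .
\]
By Proposition \ref{glue} and continuation along the positive axis, all these points, for all $n\ge k$, lie in a single component. Thus $\mathcal S_{k+1}$ is connected.

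Finally, Lemma \ref{julia} shows that every irreducible component of $\mathcal Z$ has a point with real $\alpha$. Such a point belongs to the connected set $\mathcal S_1$ of smooth points. Hence $\mathcal Z$ is irreducible. \hfill$\square$

\section{Two consequences}\label{cons}

\begin{proof}[Proof of Corollary \ref{BWcor}]
Take $P=x^{2m}$, $j=2$ and $s\in\{0,1\}$. Rescaling $x$ gives
\[
E_{2n+s}(g)=g^{1/(m+1)}\lambda_n\big(g^{-2/(m+1)}\big).
\]
The paths in Proposition \ref{glue} lift to the Riemann surface of $\log\alpha$, with both endpoints on the principal positive axis. The induction above therefore works with this surface in place of $\mathcal S_0=\C$. So any two ordered tuples of distinct levels are joined along a path that is closed in $\log\alpha$. Such a path is closed in $\log g$, and the factor $g^{1/(m+1)}$ returns to its initial value.
\end{proof}

\begin{proof}[Proof of Corollary \ref{indep}]
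Suppose that $F(\alpha,\lambda_0,\dots,\lambda_{k-1})=0$ on a real interval, where $F$ is a polynomial in the last $k$ variables with meromorphic coefficients. After clearing denominators, we may assume that the coefficients are entire. Since $\mathcal S_k$ is connected, $F$ vanishes on all of it.

For real $\alpha$, the polynomial
\[
F(\alpha,\mu_1,\dots,\mu_k)\prod_{a<b}(\mu_a-\mu_b)
\]
then vanishes whenever every $\mu_a$ lies in the infinite set $\{\lambda_n(\alpha):n\ge0\}$. It is therefore the zero polynomial. All coefficients of $F$ vanish on $\R$, and hence $F=0$.
\end{proof}

\end{document}
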